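\documentclass[11pt,a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage[colorlinks]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\m}{\mathfrak m}
\newcommand{\one}{\mathbf 1}
\newcommand{\Fam}{\mathcal I}
\newcommand{\lex}{\mathrm{lex}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Sym}{Sym}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\subset}{\subseteq}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

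\begin{document}

\title{Third dilates of matroid polytopes are Koszul}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The monomials of a Kirchhoff or Symanzik polynomial generate the base ring of a matroid. White conjectured that base rings are defined by quadrics, and Herzog and Hibi asked whether they are Koszul.

We prove that the $c$-th Veronese subring of the base ring is Koszul for every $c\geq3$, and that it has the Green--Lazarsfeld property $N_c$ for every $c\geq2$. This holds over every field and for every matroid, representable or not, and more generally for every integral generalized permutohedron. In the second statement, the missing case $c=1$ is White's conjecture, which we do not settle.

Both results come from a theorem on the base ring itself: its $i$-th syzygies have degree at most $3i$, and its Backelin rate is at most three. The proof combines a recoloring procedure for shortest exchange paths with a general criterion, which bounds all the syzygies of a semigroup ring from conditions on sums of three and four generators.
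\end{abstract}

\maketitle

%%%
\section{Introduction}

The purpose of this article is to control the relations among the bases of a matroid, together with all the higher relations among these relations, by bounds which do not depend on the matroid.

Let $M$ be a matroid on a finite set $E$ and let $K$ be a field. The \emph{base ring} of $M$ is the graded $K$-algebra generated, in degree one, by the monomials $\prod_{e\in B}x_e$, where $B$ runs over the bases of $M$. For the matroid of a connected graph these are the monomials of the Kirchhoff polynomial, and for its dual they are those of the first Symanzik polynomial. A relation among them records two ways of cutting one multiset into bases.

\medskip

Such relations play a central part in the study of Symanzik polynomials. Amini~\cite{Ami19} for graphs, and then Piquerez~\cite{Piq19} for simplicial complexes, proved a stability theorem for ratios of these polynomials by describing the connected components of an \emph{exchange graph}. Piquerez points out that his description is close to a conjecture of White~\cite{Whi80}. In its weakest form, this conjecture predicts that all the relations follow from those involving only two bases, that is, that the base ring is defined by quadrics. Herzog and Hibi~\cite{HH02} extended the problem to discrete polymatroids, and asked whether the base ring is even \emph{Koszul}, meaning that $K$ has a linear free resolution over it.

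Let us review what is known. Two strengthenings of the conjecture have recently been refuted. Larson~\cite{Lar26} showed that symmetric exchanges need not generate the ideal of relations, and the Fano matroid was shown in~\cite{BCLLM26,DFMR26} to have no quadratic Gr\"obner basis. Quadratic generation holds for graphic matroids~\cite{Bla08}, for strongly base orderable matroids~\cite{LM14}, and for regular and split matroids~\cite{Erc26}, among other classes. The Koszul property is known in fewer cases, notably for transversal polymatroids~\cite{Con07}.

For arbitrary matroids, the bounds that we know of in the literature grow with the matroid. Laso\'n~\cite{Las21} bounded the degree of a Gr\"obner basis by $(r+3)!$, where $r$ is the rank. Ercan~\cite{Erc26} lowered this to $\binom{r+1}2$, and bounded the degrees of the generators by $\max(2,r)$. As for dilations, if $P$ is a lattice polytope of dimension $d$, then the ring of $cP$ is Koszul for $c\geq d$ by Bruns, Gubeladze and Trung~\cite{BGT97}, and it has property $N_p$ for $c\geq d+p-1$ by Hering, Schenck and Smith~\cite{HSS06}. We will see that for matroid polytopes the dimension can be removed from both statements.

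\subsection{Dilates of generalized permutohedra}

Let $\rho$ be an integer-valued submodular function on the subsets of $E$, with $\rho(\emptyset)=0$. The polytope
\[ P(\rho):=\bigl\{x\in\R^E \bigm| x(E)=\rho(E)\text{ and }x(A)\leq\rho(A)\text{ for all }A\subset E\bigr\} \]
is called an \emph{integral generalized permutohedron}. Base polytopes of matroids and of discrete polymatroids are of this form. To such a polytope $P$ we attach the graded semigroup ring
\[ R(P):=\bigoplus_{k\geq0}K[kP\cap\Z^E]. \]
It is generated in degree one. If $\rho$ is the rank function of $M$, it is the base ring of $M$. The ring $R(cP)$ is the $c$-th Veronese subring of $R(P)$.

If $N$ is a finitely generated graded module over a standard graded algebra $A$, we let $t_i^A(N)$ be the largest degree in which $\Tor_i^A(N,K)$ is nonzero. Thus $A$ is Koszul if $t_i^A(K)\leq i$ for all $i$. It has \emph{property $N_p$} if $t_i^{\Sym(A_1)}(A)\leq i+1$ for $1\leq i\leq p$. In other words, $A$ is defined by quadrics and the next $p-1$ maps of its minimal resolution are linear.

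\begin{theorem} \label{thm:dilates}
Let $P$ be an integral generalized permutohedron and let $K$ be any field.
\begin{enumerate}
\item For every integer $c\geq3$, the ring $R(cP)$ is Koszul.
\item For every integer $c\geq2$, the ring $R(cP)$ has property $N_c$.
\end{enumerate}
\end{theorem}

The first point answers the question of Herzog and Hibi for all powers of a discrete polymatroid from the third one on. When $P$ is the standard simplex, the second point is Green's theorem on Veronese embeddings~\cite{Gre84}. For $c=1$ it would be White's quadratic conjecture. We stress that we do not prove this conjecture, and that the Koszul property is left open for $c=1$ and $c=2$.

\subsection{Syzygies of the base ring}

Theorem~\ref{thm:dilates} is deduced from a statement about $P$ itself. If $Q\subset\R^E$ is a second integral generalized permutohedron, we consider the $R(P)$-module
\[ N(Q,P):=\bigoplus_{k\geq0}K[(Q+kP)\cap\Z^E]. \]

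\begin{theorem} \label{thm:rate}
Set $R=R(P)$ and $S=\Sym(R_1)$. For every $i\geq1$ and every $Q$ as above,
\[ t_i^S(R)\leq3i,\qquad t_{i+1}^R(K)\leq3i,\qquad t_i^R\bigl(N(Q,P)\bigr)\leq3i-1. \]
In particular, the Backelin rate $\sup_{i\geq1}\bigl(t_{i+1}^R(K)-1\bigr)/i$ of $R$ is at most three.
\end{theorem}

For comparison, the Koszul property of $R$ would give $t_i^S(R)\leq2i$, see~\cite{ACI10}.

\subsection{Higher connectivity of exchanges}

The theorem of Piquerez and the conjecture of White are about connected components. Theorem~\ref{thm:rate} gives information of the same nature in higher dimensions.

\begin{corollary} \label{cor:poset}
Let $M$ be a matroid of positive rank whose ground set $E$ is a disjoint union of $k$ bases. Let $\Pi$ be the poset of proper nonempty subsets $X$ of $E$ such that both $X$ and $E\setminus X$ are disjoint unions of bases. Then $\widetilde H_q(\Pi;\Z)=0$ whenever $q\geq0$ and $k>3(q+1)$.
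\end{corollary}

\subsection{The method}

A classical way to bound $t_i^R(K)$ is to build a family of ideals in which each member is obtained from a smaller one by adding a generator, in such a way that the colon ideal is again in the family. These are the Koszul filtrations of~\cite{CTV01} and their generalization in~\cite{CDR01}. We take only the first step of this program. Adding the generators of the maximal ideal of $R$ in lexicographic order produces colon ideals of a special kind, whose elements are characterized by the existence of a path in an exchange digraph. We do not know how to filter these \emph{path ideals} in turn.

We prove instead two combinatorial properties of path ideals, one for sums of three lattice points and one for sums of four. Both are obtained by recoloring a shortest path. The use of shortest paths goes back to Edmonds' matroid partition algorithm, and the recoloring step is a form of Greene's multiple exchange property~\cite{Gre73}. Recoloring arguments were also used by Yamaguchi, Ogawa and Takemura~\cite{YOT14} to show that the toric ideal of the Birkhoff polytope is generated in degree at most three. We then show that the two properties control the resolution of a path ideal in every homological degree. This part is valid for an arbitrary standard graded semigroup. It relies on the description of $\Tor$ by chains of divisors, as in~\cite{LS85,PRS98}.

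\subsection*{Notations and conventions}

For $x\in\R^E$ and $A\subset E$ we put $x(A)=\sum_{e\in A}x_e$. The standard basis of $\R^E$ is $(\one_e)_{e\in E}$, and $P_\Z$ stands for $P\cap\Z^E$.

A \emph{standard graded semigroup} is a finitely generated submonoid $\Lambda$ of a lattice, with an additive degree $u\mapsto|u|\in\Z_{\geq0}$, which is generated by its elements of degree one. These elements are the \emph{atoms}. We write $w\leq u$ if $u-w\in\Lambda$. An \emph{ideal} is a subset $I\subset\Lambda$, possibly empty, such that $I+\Lambda\subset I$. We identify it with the monomial ideal of $K[\Lambda]$ that it spans, and we put
\[ I:v=\{w\in\Lambda\mid v+w\in I\}\qquad\text{for }v\in\Lambda. \]
The ideal $\Lambda\setminus\{0\}$ is denoted by $\m$. If $\Tor_i^A(N,K)=0$, then $t_i^A(N)=-\infty$.

\subsection{Structure of the paper}

Section~\ref{sec:exchange} contains the exchange lemma. In Section~\ref{sec:paths} we introduce path ideals and establish their combinatorial properties. Section~\ref{sec:criterion} proves the homological criterion, and needs only Definition~\ref{defi:removable} from the preceding sections. The results stated above are derived in Section~\ref{sec:applications}.

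%%%
\section{Exchanges in generalized permutohedra} \label{sec:exchange}

\subsection{Reminder on submodular functions}

We use the following classical facts, which go back to Edmonds~\cite{Edm70}. Proofs can be found in~\cite{Fuj05} and in~\cite[Chapters 44 and 46]{Sch03}.

\begin{itemize}
\item[(E1)] We have $P(\rho+\rho')=P(\rho)+P(\rho')$ and $P(\rho+\rho')_\Z=P(\rho)_\Z+P(\rho')_\Z$.
\item[(E2)] If $P$ and $Q$ are integral generalized permutohedra and $w\in\Z^E$, then every vertex of $Q\cap(w-P)$ is a lattice point.
\item[(E3)] Let $\emptyset=A_0\subset A_1\subset\dots\subset A_m=E$. The face of $P(\rho)$ on which $x(A_i)=\rho(A_i)$ for all $i$ is the product of the polytopes $P(\rho_i)\subset\R^{A_i\setminus A_{i-1}}$, where $\rho_i(Z)=\rho(Z\cup A_{i-1})-\rho(A_{i-1})$.
\end{itemize}

Until the end of Section~\ref{sec:paths} we fix $P=P(\rho)$, and $\Lambda$ is the semigroup of pairs $(k,u)$ with $k\geq0$ and $u\in(kP)_\Z$. By (E1) it is standard graded, and $R(P)=K[\Lambda]$. We abbreviate $(k,u)$ to $u$, so that $|u|=k$.

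A set $A\subset E$ is \emph{$u$-tight} if $u(A)=|u|\,\rho(A)$. The sets $\emptyset$ and $E$ are tight, and submodularity shows that unions and intersections of tight sets are tight. We denote by $\cl_u(A)$ the smallest $u$-tight set containing $A$. A set is $(u+v)$-tight if and only if it is both $u$-tight and $v$-tight.

\begin{definition}
The \emph{exchange digraph} $D(u)$ of $u\in\Lambda$ has vertex set $E$. For $e\neq f$, it has an arc $e\to f$, with tail $e$ and head $f$, if $u+\one_e-\one_f\in|u|P$. Its arcs are also called the \emph{arcs of $u$}.
\end{definition}

By integrality, $e\to f$ is an arc of $u$ if and only if every $u$-tight set containing $e$ contains $f$. Hence $\cl_u(A)$ consists of $A$ and of the heads of the arcs with tail in $A$. In particular, a set is $u$-tight if and only if no arc of $u$ leaves it.

\begin{lemma} \label{lem:local}
Let $x,x'\in P_\Z$ and let $A$ be an $x$-tight set.
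\begin{enumerate}
\item If $x'=x$ on $A$, then every arc of $x$ with tail in $A$ is an arc of $x'$.
\item If $x'=x$ outside $A$, then every arc of $x$ with head outside $A$ is an arc of $x'$.
\end{enumerate}
\end{lemma}

\begin{proof}
In both cases $A$ is $x'$-tight. Thus $x$ and $x'$ lie on the face defined by $A$, which by (E3) is the product of a polytope in $\R^A$ and a polytope in $\R^{E\setminus A}$. Since no arc of $x$ leaves $A$, the arc $e\to f$ under consideration has both ends in $A$ in the first case, and both ends outside $A$ in the second. So $x+\one_e-\one_f$ lies on the same face, and it differs from $x$ only in the factor where $x$ and $x'$ agree. Therefore $x'+\one_e-\one_f$ lies on the face as well.
\end{proof}

\subsection{Splicing two lattice points}

The next lemma is a version, for submodular functions, of the multiple exchange property of bases~\cite{Gre73}.

\begin{lemma}[Splicing] \label{lem:splice}
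Let $x,y\in P_\Z$ and let $A\subset T\subset E$. Assume that $A$ is $x$-tight and that $T$ is $y$-tight. Then there exist $x',y'\in P_\Z$ such that
\[ x'+y'=x+y,\qquad y'=x\text{ on }A,\qquad y'=y\text{ outside }T. \]
In particular, $x'=x$ outside $T$.
\end{lemma}

\begin{proof}
Let $Q$ be the set of points of $P$ which agree with $x$ on $A$ and with $y$ outside $T$. Applying (E3) to $A$, to $T$ and to the chain $A\subset T$, we see that $Q=P(\kappa)$ for the submodular function
\[ \kappa(Z)=x(Z\cap A)+\rho\bigl((Z\cap T)\cup A\bigr)-\rho(A)+y(Z\setminus T). \]
By (E1), it suffices to check that $x+y\in P(\rho+\kappa)$. Since $x(A)=\rho(A)$, for every $Z\subset E$ we have
\begin{align*}
(x+y)(Z)-\kappa(Z)
 &= x(Z\cup A)+y(Z\cap T)-\rho\bigl((Z\cap T)\cup A\bigr) \\
 &\leq \rho(Z\cup A)+\rho(Z\cap T)-\rho\bigl((Z\cap T)\cup A\bigr) \\
 &\leq \rho(Z).
\end{align*}
The last step is submodularity for the sets $Z$ and $(Z\cap T)\cup A$, whose union is $Z\cup A$ and whose intersection is $Z\cap T$. For $Z=E$ both inequalities are equalities, because $T$ is $y$-tight.
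\end{proof}

%%%
\section{Path ideals} \label{sec:paths}

\subsection{Definition and colon ideals}

\begin{definition}
Let $\Gamma$ be a digraph with vertex set $E$, let $X\subset E$ and let $t\in E$. The \emph{path ideal} $I(\Gamma,X,t)$ is the set of $u\in\Lambda$ such that $\Gamma\cup D(u)$ contains a directed path from $X$ to $t$. We denote by $\Fam_P$ the family of finite unions of path ideals, the empty union included.
\end{definition}

A set is left by no arc of $u+v$ if and only if it is left by no arc of $u$ and by no arc of $v$. Consequently,
\begin{equation} \label{eqn:reach}
\text{the same vertices are reachable from $X$ in $\Gamma\cup D(u+v)$ and in $\Gamma\cup D(u)\cup D(v)$.}
\end{equation}
This shows that $I(\Gamma,X,t)$ is indeed an ideal, and that
\begin{equation} \label{eqn:colon}
I(\Gamma,X,t):v=I\bigl(\Gamma\cup D(v),X,t\bigr).
\end{equation}
Hence $I:v\in\Fam_P$ for all $I\in\Fam_P$ and $v\in\Lambda$.

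\subsection{The lexicographic filtration}

We identify $E$ with $\{1,\dots,n\}$, and we write $z'>_\lex z$ if the first nonzero coordinate of $z'-z$ is positive.

\begin{proposition} \label{prop:lex}
Let $Q\subset\R^E$ be an integral generalized permutohedron and let $z\in Q_\Z$. Then
\[ I_z:=\bigl\{u\in\Lambda\bigm| z+u-z'\in|u|P\text{ for some }z'\in Q_\Z\text{ with }z'>_\lex z\bigr\} \]
belongs to $\Fam_P$.
\end{proposition}

\begin{proof}
In this proof, the arcs and the tight sets of $z$ are taken with respect to $Q$. For $e\in E$, let $\Gamma_e$ consist of the arcs of $z$ with both ends larger than $e$, and let $X_e$ be the set of $f>e$ such that $e\to f$ is an arc of $z$. We show that
\[ I_z=\bigcup_{e\in E}I(\Gamma_e,X_e,e). \]

Let $u\in I(\Gamma_e,X_e,e)$. Take a path from some $f\in X_e$ to $e$ in $\Gamma_e\cup D(u)$, and close it with the arc $e\to f$. Attach to each arc $a\to b$ the vector $\one_a-\one_b$. These vectors sum to zero along the cycle. Let $v$ be the sum over $e\to f$ and over the arcs of the path which belong to $\Gamma_e$. Then $v_e=1$, and $v_i=0$ for $i<e$. Moreover $v$ is a sum over arcs of $z$, and $-v$ is a sum over arcs of $u$. By convexity, for small $\varepsilon>0$ the point $z+\varepsilon v$ lies in $Q\cap(z+u-|u|P)$. The lexicographically largest point $z'$ of this polytope therefore satisfies $z'>_\lex z$. It is a vertex, hence a lattice point by (E2). Thus $u\in I_z$.

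Conversely, let $u\in I_z$ and let $z'$ be as in the definition. Put $v=z'-z$, and let $e$ be the first index with $v_e\neq0$, so that $v_e>0$. Let $G$ be the set of vertices reachable from $X_e$ in $\Gamma_e\cup D(u)$, and suppose that $e\notin G$. As $G$ is $u$-tight and $u-v\in|u|P$, we have $v(G)\geq0$. Put
\[ G'=\{e\}\cup\{g\in G\mid g>e\}\qquad\text{and}\qquad A=\cl_z(G'). \]
By the definitions of $X_e$ and $\Gamma_e$, every element of $A\setminus G'$ is smaller than $e$. Since $v$ vanishes on the elements smaller than $e$, we get $v(A)=v_e+v(G)>0$. This is impossible, because $A$ is $z$-tight and $z+v\in Q$. Hence $e\in G$.
\end{proof}

\subsection{Recoloring a shortest path}

Fix a path ideal $I=I(\Gamma,X,t)$ and an element $u\in I$ of degree $k$. We call the integers $1,\dots,k$ \emph{colors}.

\begin{definition}
A \emph{routing} of $u$ consists of
\begin{itemize}
\item a decomposition $u=x_1+\dots+x_k$ into atoms,
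\item a directed path $e_0\to e_1\to\dots\to e_\ell$ with $e_0\in X$ and $e_\ell=t$,
\item labels $c_1,\dots,c_\ell\in\{0,1,\dots,k\}$ such that $e_{i-1}\to e_i$ is an arc of $\Gamma$ if $c_i=0$, and an arc of $x_{c_i}$ otherwise.
\end{itemize}
The routing is \emph{taut} if $\Gamma\cup D(x_1)\cup\dots\cup D(x_k)$ has no shorter path from $X$ to $t$.
\end{definition}

By~\eqref{eqn:reach}, every decomposition of $u$ into atoms is part of a routing. Note that the label $0$ is not a color. If the color $a$ does not occur among the labels, then $u-x_a\in I$.

\begin{lemma}[Recoloring] \label{lem:recolor}
Consider a taut routing. Let $b$ be a color which occurs for the first time at position $j$. Let $a\neq b$ be a color, and assume that $j=1$ or $c_{j-1}\neq a$. Then $u$ has a routing with the same path, with the same atoms $x_i$ for $i\notin\{a,b\}$, and whose labels are obtained by changing to $b$ every label $a$ located before position $j$.
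\end{lemma}

\begin{proof}
We measure distances from $X$ in $\Gamma\cup D(x_1)\cup\dots\cup D(x_k)$. Since the routing is taut, $e_i$ is at distance exactly $i$. Put
\[ A=\cl_{x_a}\bigl(\{e_i\mid i\leq j-3\}\bigr),\qquad T=\cl_{x_b}(A),\qquad T'=\cl_{x_a}(T). \]
Each closure adds only heads of arcs starting in the previous set. So the elements of $A$, $T$ and $T'$ are at distance at most $j-2$, $j-1$ and $j$, respectively. By Lemma~\ref{lem:splice}, there are atoms $x_a'$ and $x_b'$ with $x_a'+x_b'=x_a+x_b$ such that
\[ x_b'=x_a\text{ on }A,\qquad x_b'=x_b\text{ outside }T,\qquad x_a'=x_a\text{ outside }T. \]
We check the arcs $e_{i-1}\to e_i$ labeled $a$ or $b$ with Lemma~\ref{lem:local}.
\begin{itemize}
\item If $c_i=a$ and $i<j$, then $i\leq j-2$. The tail lies in the $x_a$-tight set $A$, so this is an arc of $x_b'$.
\item If $c_i=b$, then $i\geq j$. The head lies outside the $x_b$-tight set $T$, so this is an arc of $x_b'$.
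\item If $c_i=a$ and $i>j$, then the head lies outside the $x_a$-tight set $T'$. As $T\subset T'$, we have $x_a'=x_a$ outside $T'$, so this is an arc of $x_a'$. \qedhere
\end{itemize}
\end{proof}

\subsection{Removable atoms}

The following definition makes sense in any standard graded semigroup.

\begin{definition} \label{defi:removable}
Let $I$ be an ideal and let $u\in I$. An atom $x\leq u$ is \emph{removable for $(I,u)$} if $u-x\in I$. We denote by $\Omega(I,u)$ the poset of all $w<u$ such that $x\leq w$ for some removable atom $x$.
\end{definition}

If $w\leq u$, then $w\in I:(u-w)$, and
\begin{equation} \label{eqn:removable}
\text{an atom $x\leq w$ is removable for $(I,u)$ if and only if it is so for $(I:(u-w),w)$.}
\end{equation}

\begin{proposition} \label{prop:three}
Let $I\in\Fam_P$ and $u\in I$. Every $w\leq u$ of degree at least three lies above an atom which is removable for $(I,u)$.
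\end{proposition}

\begin{proof}
By~\eqref{eqn:colon} and~\eqref{eqn:removable} we may assume that $w=u$, and then that $I$ is a path ideal. Put $k=|u|\geq3$. Among the routings of $u$ with $\ell$ minimal, which are all taut, choose one maximizing the length $m$ of the longest initial segment of labels which misses some color.

Suppose that $m<\ell$. Then the color $b=c_{m+1}$ occurs for the first time at position $j=m+1$. As $k\geq3$, there is a color $a$ different from $b$ and from $c_{j-1}$. After applying Lemma~\ref{lem:recolor}, the first $j$ labels miss the color $a$, which contradicts the choice of the routing. Hence $m=\ell$. Some color $a$ does not occur at all, and $x_a$ is removable.
\end{proof}

When $\Gamma$ has no arc, this says that two decompositions whose sums differ by $\one_e-\one_f$ can be chosen with a common atom, provided that they have at least three terms. For matroids, this is the subject of Laso\'n's common basis conjecture~\cite{Las21}, for which Ercan~\cite{Erc26} obtained thresholds depending on the rank.

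The next proposition compares the different removable atoms.

\begin{proposition} \label{prop:four}
Let $I\in\Fam_P$ and let $u\in I$ have degree four. Then $\Omega(I,u)$ is connected.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:three}, the poset $\Omega(I,u)$ contains $u-x$ for every atom $x\leq u$, and these are its maximal elements. Let $\gamma(x)$ be the connected component of $u-x$. We must show that $\gamma$ is constant. If $I_0\subset I$ is a path ideal containing $u$, then $\Omega(I_0,u)$ is a subposet of $\Omega(I,u)$ with the same maximal elements. So we may assume that $I$ is a path ideal.

\begin{claim} \label{claim:four}
If $u=x_1+x_2+x_3+x_4$ is a decomposition into atoms, then the four components $\gamma(x_i)$ are equal.
\end{claim}

Let us first deduce the proposition. By the claim, $\gamma(x)=\gamma(x')$ whenever $x+x'\leq u$. Let $z\leq u$ be an atom which is not the lexicographically largest atom below $u$. Then $u-z\in I_z$, where $I_z$ is the ideal of Proposition~\ref{prop:lex} for $Q=P$. As $|u-z|=3$, Proposition~\ref{prop:three} gives an atom $x$ with $u-z-x\in I_z$. This means that there is an atom $z'>_\lex z$ with $z'\leq u-x$. Hence $\gamma(z)=\gamma(x)=\gamma(z')$. By iteration, $\gamma(z)$ is the value of $\gamma$ at the largest atom below $u$.

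\smallskip

It remains to prove the claim. For a routing of $u$, let $m_q$ be the length of the longest initial segment of labels in which at most $q$ colors occur. We prove the claim for the decomposition underlying each routing, by induction on the triple $(\ell,\ell-m_3,\ell-m_2)$ in lexicographic order. If the routing is not taut, the same decomposition carries a shorter routing and we are done. So we assume that it is taut.

Suppose first that some color, say $1$, does not occur. Then $x_1$ is removable. It lies below $u-x_2$, $u-x_3$ and $u-x_4$, so these three elements are in the component of $x_1$. By Proposition~\ref{prop:three}, there is a removable atom $x\leq u-x_1$. The relations
\[ u-x_1\ \geq\ x\ \leq\ x+x_1\ \geq\ x_1 \]
hold in $\Omega(I,u)$, and they put $u-x_1$ in the same component.

Suppose now that the four colors occur. We number them in order of first appearance, and we let $j_1<j_2<j_3<j_4$ be the positions where they first appear. Then $m_2=j_3-1$ and $m_3=j_4-1$.

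At least two colors $a\in\{1,2,3\}$ differ from $c_{j_4-1}$. For each of them, apply Lemma~\ref{lem:recolor} with $b=4$. In the new routing the first $j_4$ labels miss $a$, so $m_3$ has increased and the induction hypothesis applies. The two atoms $x_i$ with $i\in\{1,2,3\}\setminus\{a\}$ have not changed, so $\gamma$ takes the same value on them. The two choices of $a$ together give
\[ \gamma(x_1)=\gamma(x_2)=\gamma(x_3). \]

Finally, choose $a\in\{1,2\}$ different from $c_{j_3-1}$, and apply Lemma~\ref{lem:recolor} to the original routing with $b=3$. The color $4$ still appears first at position $j_4$, so $m_3$ has not decreased. The first $j_3$ labels now miss both $a$ and $4$, so $m_2$ has increased. The atoms $x_{3-a}$ and $x_4$ have not changed, and the induction hypothesis gives $\gamma(x_{3-a})=\gamma(x_4)$. This proves the claim.
\end{proof}

\begin{example} \label{ex:two}
Proposition~\ref{prop:three} fails in degree two. Binary examples of this failure are given in~\cite{Erc26}; here is one that is easy to check. Let $f,a_1,a_2,a_3$ be a basis of $\mathbb F_2^4$, put $b_i=a_i+f$ and $p=a_1+a_2+a_3$, and let $P$ be the base polytope of the matroid of these eight vectors. Identifying bases with their indicator vectors, set
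\[ u=\{p,a_1,b_1,a_2\}+\{p,a_3,b_3,b_2\}. \]
Then $u+\one_f-\one_p=\{f,a_1,a_2,a_3\}+\{p,b_1,b_2,b_3\}$ is a sum of two bases, so $f\to p$ is an arc of $u$.

In any decomposition of $u$, both bases contain $p$. If one of them met each pair $\{a_i,b_i\}$ exactly once, so would the other. One of the two would then contain an even number of the $b_i$, and its elements would sum to zero. Hence each basis $B\leq u$ contains a pair $\{a_i,b_i\}$, and $\{f,a_i,b_i\}$ is a $B$-tight set containing $f$ but not $p$. So $u$ is a minimal generator of degree two of $I(\emptyset,\{f\},p)$.
\end{example}

%%%
\section{A criterion for linear growth of syzygies} \label{sec:criterion}

In this section $\Lambda$ is any standard graded semigroup. We put $R=K[\Lambda]$ and $S=\Sym(R_1)$. We abbreviate $\Tor_j^R(N,K)$ to $\Tor_j(N)$ and $t_j^R(N)$ to $t_j(N)$. When $N$ is $\Lambda$-graded, $\Tor_j(N)_u$ is the component of degree $u\in\Lambda$.

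\begin{theorem} \label{thm:criterion}
Let $\Fam$ be a family of ideals of $\Lambda$ with the following properties.
\begin{itemize}
\item[(C1)] If $I\in\Fam$ and $v\in\Lambda$, then $I:v\in\Fam$.
\item[(C2)] If $I\in\Fam$ and $u\in I$ has degree three, then some atom is removable for $(I,u)$.
\item[(C3)] If $I\in\Fam$ and $u\in I$ has degree four, then $\Omega(I,u)$ is connected.
\item[(C4)] The module $\m$ has a finite filtration by graded submodules whose successive quotients are of the form $(R/I)(-1)$ with $I\in\Fam$.
\end{itemize}
Then $t_j(I)\leq3j+2$ for all $I\in\Fam$ and $j\geq0$. Moreover, $t_j(\m)\leq3j$ and $t_j^S(R)\leq3j$ for all $j\geq1$.
\end{theorem}

Here is the plan of the proof. Let $u\in I$ have degree larger than $3j+2$. We first show that $\Tor_j(I)_u$ is spanned by classes which come from the ideals $I:x$, where $x$ is a removable atom. We then show that each such class comes from $I$ itself through multiplication by $x$, so that it is zero. Two preliminary tools are needed.

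\subsection{Chains of divisors}

Let $I\subset J$ be ideals of $\Lambda$ and let $u\in\Lambda$. We define a complex $C(J/I,u)$ of vector spaces. In homological degree $j$, it has as a basis the chains
\[ u_0<u_1<\dots<u_j=u\qquad\text{with }u_0\in J\setminus I. \]
The differential is $\sum_{i=0}^{j-1}(-1)^i\partial_i$, where $\partial_i$ deletes $u_i$, and where a chain starting in $I$ is read as zero. Sending a chain to the tensor of monomials $u_0\otimes(u_1-u_0)\otimes\dots\otimes(u_j-u_{j-1})$ identifies $C(J/I,u)$ with the component of degree $u$ of the normalized bar complex $(J/I)\otimes_K\m^{\otimes\bullet}$. Therefore
\[ H_j\bigl(C(J/I,u)\bigr)=\Tor_j(J/I)_u. \]
We write $C(J,u)$ when $I$ is empty. For $u\in J$, this is the augmented chain complex of a poset, up to a shift:
\begin{equation} \label{eqn:poset}
\Tor_j(J)_u\simeq\widetilde H_{j-1}\bigl(\{w\in J\mid w<u\};K\bigr).
\end{equation}

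\begin{lemma} \label{lem:crossing}
Let $I\subset J$ be ideals and let $u\in I$. The complex $C(J/I,u)$ has a finite increasing filtration $0=F_{-1}\subset F_0\subset F_1\subset\cdots$ such that
\[ H_j(F_d/F_{d-1})\simeq\bigoplus_{\substack{a\in J\setminus I\\ a<u,\ |a|=d}}\ \bigoplus_{p+q=j-1}\Tor_p(J)_a\otimes\Tor_q(I:a)_{u-a}. \]
\end{lemma}

\begin{proof}
A basis chain starts outside $I$ and ends in $I$. Let $a=u_p$ be its last element outside $I$, and let $F_d$ be spanned by the chains with $|a|\leq d$. Deleting an element other than $a$ does not change $a$. Deleting $a$ gives zero if $p=0$, and an element of $F_{|a|-1}$ if $p>0$. So the $F_d$ are subcomplexes, and $F_d/F_{d-1}$ is a direct sum indexed by the elements $a$ of degree $d$.

A chain in the summand of $a$ is a pair formed by a chain $u_0<\dots<u_p=a$ with $u_0\in J$ and a chain $u_{p+1}-a<\dots<u_j-a=u-a$ starting in $I:a$. Every such pair occurs, since $a\notin I$ implies $u_0\notin I$ and $0\notin I:a$. Up to signs, the summand is thus $C(J,a)\otimes C(I:a,u-a)$ shifted by one. The K\"unneth formula concludes the proof.
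\end{proof}

\subsection{Change of rings}

The estimates below are of a standard type, compare~\cite{ACI10}. We give the proof because we need them in a bounded range of homological degrees.

\begin{lemma} \label{lem:change}
Let $j\geq1$ and assume that $t_p(\m)\leq3p$ for $1\leq p\leq j$.
\begin{enumerate}
\item We have $t_p^S(R)\leq3p$ for $0\leq p\leq j$.
\item Let $J$ be an ideal containing all the elements of degree at least three. Then $t_1(J)\leq4$, and $t_p(J)\leq3p$ for $2\leq p\leq j$.
\end{enumerate}
\end{lemma}

\begin{proof}
The modules $\Tor^S_b(R,K)$ are annihilated by $\m$. So for a graded $R$-module $N$, the change of rings spectral sequence takes the form
\[ E^2_{a,b}=\Tor_a(N)\otimes_K\Tor_b^S(R,K)\ \Longrightarrow\ \Tor_{a+b}^S(N,K). \]
Its differentials $E^r_{a,b}\to E^r_{a-r,b+r-1}$ preserve the internal degree.

Take $N=K$ and $1\leq p\leq j$. We have $E^2_{0,p}=\Tor_p^S(R,K)$, and no nonzero differential starts from this position. Moreover $E^\infty_{0,p}$ is concentrated in degree $p$. Hence
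\[ t_p^S(R)\leq\max\Bigl(p,\ \max_{2\leq r\leq p+1}\bigl(t_r(K)+t^S_{p-r+1}(R)\bigr)\Bigr). \]
Since $t_r(K)=t_{r-1}(\m)\leq3(r-1)$ and $t_0^S(R)=0$, the first point follows by induction on $p$.

Now take $N=J$ and $0\leq p\leq j$. The module $R/J$ lives in degrees at most two, so the Koszul complex gives $t_{p+1}^S(R/J)\leq p+3$. With the first point, we get $t_p^S(J)\leq\max(3p,p+3)$. We have $E^2_{p,0}=\Tor_p(J)$, and no nonzero differential arrives at this position. Hence
\[ t_p(J)\leq\max\Bigl(3p,\ p+3,\ \max_{2\leq r\leq p}\bigl(t_{p-r}(J)+3(r-1)\bigr)\Bigr). \]
This gives $t_0(J)\leq3$ and $t_1(J)\leq4$. For $p\geq2$, we know by induction that $t_{p-r}(J)\leq3(p-r)+3$ for $2\leq r\leq p$, and we obtain $t_p(J)\leq3p$.
\end{proof}

\subsection{Proof of the criterion}

By (C1), (C2) and~\eqref{eqn:removable}, if $I\in\Fam$ and $u\in I$, then
\begin{equation} \label{eqn:above}
\text{every $w\leq u$ of degree at least three lies above an atom removable for $(I,u)$.}
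\end{equation}
In particular, every $I\in\Fam$ is generated in degree at most two, that is, $t_0(I)\leq2$.

We argue by induction. Let $j\geq1$, and assume that
\begin{equation} \label{eqn:induction}
t_q(I)\leq3q+2\qquad\text{for all }I\in\Fam\text{ and }0\leq q<j.
\end{equation}
For $1\leq p\leq j$ and $I\in\Fam$ we have $t_p(R/I)\leq t_{p-1}(I)\leq3p-1$. Thus (C4) gives
\[ t_p(\m)\leq3p\qquad\text{for }1\leq p\leq j, \]
and Lemma~\ref{lem:change} applies. In particular $t_j^S(R)\leq3j$. The whole theorem will follow once we extend~\eqref{eqn:induction} to $q=j$.

Fix $I\in\Fam$ and $u\in\Lambda$ with
\[ |u|\geq3j+3. \]
We have to prove that $\Tor_j(I)_u=0$. This is clear if $u\notin I$, and also if $I=\Lambda$. So we assume that $u\in I$ and $0\notin I$. From now on, removable means removable for $(I,u)$.

Let $J$ be the ideal generated by $I$, by the removable atoms, and by all the elements of degree at least three.

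\begin{claim} \label{claim:J}
Let $a\in J\setminus I$ with $a<u$.
\begin{enumerate}
\item If $\Tor_0(J)_a\neq0$, then $a$ is a removable atom.
\item If $1\leq p\leq j$ and $\Tor_p(J)_a\neq0$, then $|a|\leq3p$.
\end{enumerate}
\end{claim}

\begin{proof}
No element below $a$ belongs to $I$. By~\eqref{eqn:above}, an element $w\leq a$ therefore lies in $J$ if and only if it lies above a removable atom. This proves the first point.

By Lemma~\ref{lem:change}, the second point can only fail for $p=1$ and $|a|=4$. In this case, by~\eqref{eqn:removable},
\[ \{w\in J\mid w<a\}=\Omega\bigl(I:(u-a),a\bigr). \]
This poset is connected by (C1) and (C3). So $\Tor_1(J)_a=0$ by~\eqref{eqn:poset}.
\end{proof}

For an atom $x\leq u$, multiplication by $x$ sends $I:x$ to $I$. It induces a map
\[ \mu_x\colon\Tor_j(I:x)_{u-x}\longrightarrow\Tor_j(I)_u, \]
which is given on chains by adding $x$ to every term.

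\begin{claim} \label{claim:span}
The space $\Tor_j(I)_u$ is spanned by the images of the maps $\mu_x$, where $x$ runs over the removable atoms.
\end{claim}

\begin{proof}
By Lemma~\ref{lem:change} we have $t_j(J)\leq\max(4,3j)<|u|$. Hence $\Tor_j(J)_u=0$, and the connecting map
\[ \delta\colon\Tor_{j+1}(J/I)_u\longrightarrow\Tor_j(I)_u \]
is onto. We filter $C(J/I,u)$ as in Lemma~\ref{lem:crossing}. For $d\geq2$, the space $H_{j+1}(F_d/F_{d-1})$ is a sum of terms
\[ \Tor_p(J)_a\otimes\Tor_q(I:a)_{u-a},\qquad p+q=j,\quad|a|=d. \]
The terms with $p=0$ vanish by the first point of Claim~\ref{claim:J}. If $p\geq1$, then $q<j$. By the second point of that claim and by~\eqref{eqn:induction}, a nonzero term would give
\[ |u|=|a|+|u-a|\leq3p+(3q+2)=3j+2, \]
which is not the case. So $H_{j+1}(F_d/F_{d-1})=0$ for all $d\geq2$, and $H_{j+1}(F_1)$ maps onto $\Tor_{j+1}(J/I)_u$.

As $0\notin J$, the complex $F_1$ is spanned by the chains $x<u_1<\dots<u$, where $x\notin I$ is a removable atom and $u_1\in I$. It is the direct sum, over these atoms, of the complexes $C(I:x,u-x)$ shifted by one. To compute $\delta$ on a cycle of the summand of $x$, we view the cycle in $C(J,u)$ and apply the differential. The terms which keep $x$ cancel, and what remains is obtained by deleting $x$ from each chain. So $\delta$ restricts to $\mu_x$ on this summand.
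\end{proof}

\begin{claim} \label{claim:zero}
If $x$ is a removable atom, then $\mu_x=0$.
\end{claim}

\begin{proof}
Put $I'=I:x$ and $u'=u-x$. Then $I\subset I'$, and $u'\in I$ because $x$ is removable. So Lemma~\ref{lem:crossing} applies to $C(I'/I,u')$. If $\Tor_j(I'/I)_{u'}$ were nonzero, there would be an element $a$ and integers $p,q\geq0$ with $p+q=j-1$ such that
\[ \Tor_p(I')_a\neq0\qquad\text{and}\qquad\Tor_q(I:a)_{u'-a}\neq0. \]
Both ideals belong to $\Fam$, so~\eqref{eqn:induction} would give $|u'|\leq(3p+2)+(3q+2)=3j+1$. But $|u'|\geq3j+2$. Hence $\Tor_j(I'/I)_{u'}=0$, and the inclusion $I\subset I'$ induces a surjection
\[ \Tor_j(I)_{u'}\longrightarrow\Tor_j(I')_{u'}. \]
The composition of this surjection with $\mu_x$ is induced by multiplication by $x$ on the module $I$. It is zero, since $\m$ annihilates $\Tor_j^R(I,K)$. Thus $\mu_x=0$.
\end{proof}

Claims~\ref{claim:span} and~\ref{claim:zero} give $\Tor_j(I)_u=0$. This completes the induction and the proof of Theorem~\ref{thm:criterion}. \qed

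%%%
\section{Syzygies of base rings and of their Veronese subrings} \label{sec:applications}

We return to an integral generalized permutohedron $P$, with $R=R(P)$ and $S=\Sym(R_1)$.

\subsection{The rate of the base ring}

\begin{proof}[Proof of Theorem~\ref{thm:rate}]
By (E1), the module $N(Q,P)$ is generated by its part of degree zero, which has basis $Q_\Z$. Add these generators one at a time, in decreasing lexicographic order. The quotient obtained when $z$ is added is $R/I_z$, where $I_z$ is the ideal of Proposition~\ref{prop:lex}, and $I_z\in\Fam_P$.

Since $\m\simeq N(P,P)(-1)$, the family $\Fam_P$ satisfies (C4). It satisfies (C1) by~\eqref{eqn:colon}, (C2) by Proposition~\ref{prop:three}, and (C3) by Proposition~\ref{prop:four}. For $i\geq1$, Theorem~\ref{thm:criterion} now gives $t_i^S(R)\leq3i$ and $t_{i+1}^R(K)=t_i^R(\m)\leq3i$. For a general $Q$, the filtration gives
\[ t_i^R\bigl(N(Q,P)\bigr)\leq\max_zt_{i-1}^R(I_z)\leq3i-1. \qedhere \]
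\end{proof}

\subsection{The Koszul property}

The passage from the rate of a ring to the Koszul property of its Veronese subrings is due to Backelin~\cite{Bac86}, and it was extended to modules in~\cite{ABH95}. In our setting the argument is short. We use the following standard fact: for an exact sequence $\cdots\to N_1\to N_0\to N\to0$ of graded $A$-modules,
\begin{equation} \label{eqn:complex}
t_i^A(N)\leq\max_{0\leq p\leq i}t_{i-p}^A(N_p).
\end{equation}
For a graded module $N$, we put $N^{(c)}=\bigoplus_kN_{ck}$. This operation is exact.

\begin{theorem} \label{thm:linear}
Let $c\geq3$. For every integral generalized permutohedron $Q\subset\R^E$, the module $N(Q,cP)$ has a linear resolution over $R(cP)$.
\end{theorem}

\begin{proof}
Put $A=R(cP)$. We show by induction on $i$ that $t_i^A(N(Q,cP))\leq i$ for all $Q$. This holds for $i=0$ by (E1).

Let $i\geq1$, and let $G_\bullet$ be the minimal free resolution of $N(Q,P)$ over $R$. Then $G_\bullet^{(c)}$ is a resolution of $N(Q,cP)$ by $A$-modules. The module $G_0^{(c)}$ is free, so it does not contribute to~\eqref{eqn:complex}. For $p\geq1$, Theorem~\ref{thm:rate} shows that $G_p$ is a sum of modules $R(-a)$ with $a\leq3p\leq cp$. We have
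\[ R(-a)^{(c)}\simeq N\bigl((bc-a)P,\,cP\bigr)(-b),\qquad\text{where }b=\lceil a/c\rceil\leq p. \]
By the induction hypothesis, $t_{i-p}^A(G_p^{(c)})\leq(i-p)+p=i$ for $1\leq p\leq i$. We conclude with~\eqref{eqn:complex}.
\end{proof}

The maximal ideal of $R(cP)$ is $N(cP,cP)(-1)$. So the case $Q=cP$ shows that $R(cP)$ is Koszul, which is the first point of Theorem~\ref{thm:dilates}.

\subsection{Property \texorpdfstring{$N_c$}{Nc}}

We follow the method of Bruns, Conca and R\"omer~\cite{BCR11}. Let $c\geq2$ and put $T=\Sym(S_c)$. For $0\leq s<c$, consider the $T$-module $V_s=\bigoplus_{k\geq0}S_{ck+s}$. The space $\Tor_i^T(V_s,K)_k$ is the part of degree $ck+s$ of the $i$-th homology of the Koszul complex of $S$ on the monomials of degree $c$. By~\cite{BCR11}, which extends Green's theorem to every field, this homology vanishes in all degrees at least $ic+i+c$. In other words,
\begin{equation} \label{eqn:green}
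\Tor_i^T(V_s,K)_k=0\qquad\text{if }ck+s\geq ic+i+c.
\end{equation}
In particular, $t_i^T(V_s)\leq i+1$ for $i\leq c$. We also have $t_0^T(V_s)=0$.

\begin{proof}[Proof of the second point of Theorem~\ref{thm:dilates}]
Put $A=R(cP)$. After a linear change of variables, $T$ is obtained from $\Sym(A_1)$ by adjoining variables which act as zero on $A$. Hence $\Tor_i^{\Sym(A_1)}(A,K)$ is a direct summand of $\Tor_i^T(A,K)$. It is therefore enough to prove that $t_i^T(A)\leq i+1$ for $1\leq i\leq c$.

Let $G_\bullet$ be the minimal free resolution of $R$ over $S$. Then $G_\bullet^{(c)}$ resolves $A$ by $T$-modules. By Theorem~\ref{thm:rate}, $G_p^{(c)}$ is a sum of modules
\[ S(-a)^{(c)}\simeq V_{bc-a}(-b),\qquad\text{where }a\leq3p\text{ and }b=\lceil a/c\rceil. \]
In view of~\eqref{eqn:complex}, we have to check that
\[ b+t_{i-p}^T(V_{bc-a})\leq i+1\qquad\text{for }0\leq p\leq i\leq c. \]
If $b\leq p$, this follows from $t_{i-p}^T(V_s)\leq i-p+1$. This covers every case with $c\geq3$.

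It remains to treat $c=2$ and $b>p$. Then $p\in\{1,2\}$ and $b=p+1$. If $p=i$, the left-hand side is $i+1$. Otherwise $p=1$, $i=2$ and $a=3$. In this case~\eqref{eqn:green} gives $t_1^T(V_1)\leq1$, so the left-hand side is at most $3$.
\end{proof}

\subsection{Matroids and Symanzik polynomials}

\begin{proof}[Proof of Corollary~\ref{cor:poset}]
Let $P$ be the base polytope of $M$, and let $u\in\Lambda$ be the indicator vector of $E$, which has degree $k$. The poset $\Pi$ is $\{w\in\m\mid w<u\}$. By~\eqref{eqn:poset} and Theorem~\ref{thm:rate},
\[ \widetilde H_q(\Pi;K)\simeq\Tor_{q+1}^R(\m,K)_u=0\qquad\text{if }q\geq0\text{ and }k>3(q+1). \]
This holds for every field $K$, so the universal coefficient theorem gives the vanishing over $\Z$.
\end{proof}

\begin{example}
Let $\Delta$ be a finite simplicial complex. As explained in~\cite{Piq19}, the monomials of the Kirchhoff polynomial of $\Delta$ correspond to its $0$-forests, which are the bases of a matroid. Those of the Symanzik polynomial correspond to the bases of the dual matroid. Those of a Symanzik polynomial with linearly independent parameters correspond to the bases of the dual of a quotient. Theorems~\ref{thm:dilates} and~\ref{thm:rate} thus apply to the algebra generated by the monomials of any of these polynomials. The bounds depend neither on the dimension nor on the size of $\Delta$, and they are not affected by torsion in its homology.
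\end{example}

\begin{remark}
Let us indicate where the argument stops. If the ideals $I_z$ were always generated by atoms, the filtration of $\m$ would prove White's quadratic conjecture. Example~\ref{ex:two} shows that path ideals need not be generated by atoms, so that this conjecture requires a further idea. The same example accounts for the constant three. In Claim~\ref{claim:zero}, each new homological degree costs two for a generator of a path ideal, and one for the removable atom.
\end{remark}

\end{document}
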